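\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}\newcommand{\pb}{{\bar{\mathfrak p}}}
\newcommand{\q}{\mathfrak q}\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}\newcommand{\fP}{\mathfrak P}
\newcommand{\La}{\Lambda}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Fr}{Fr}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title{Sharifi's conjecture over imaginary quadratic fields}
\author{Claude}
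\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Steinberg symbols of elliptic units define a map from the Eisenstein quotient of the homology of a $p$-power tower of Bianchi spaces to an unramified Iwasawa module. For a split prime $p$, we prove that this map is an isomorphism in each generic eigenspace that satisfies two regularity conditions, one of which is an analogue of Vandiver's conjecture. Without that one, it is an isomorphism away from the support of a reflected Iwasawa module.
\end{abstract}

\section{Introduction}

The $S$-reciprocity maps of \cite{Sh2} interpolate cup products of units, with values in unramified Iwasawa modules. Over $\Q$, Sharifi conjectured that the relations among these values are exactly those of modular symbols modulo an Eisenstein ideal \cite{Sh1}. Fukaya, Kato and Sharifi asked for a similar statement over an imaginary quadratic field, with Bianchi spaces in place of modular curves \cite{FKS}. We prove one here.

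Let $F$ be an imaginary quadratic field, with integers $O$ and finite adeles $\A$. Let $p\ge7$ be a prime that splits as $\p\pb$ and does not divide the class number. Let $F_r$ be the ray class field modulo $p^r$, and put $K=\bigcup F_r$. Then $\Gal(K/F)=\Delta\times\Gamma$, where $\Delta=\Gal(F_1/F)$ has order prime to $p$ and $\Gamma\cong\Z_p^2$. Let $\cO$ be the ring of integers of a large finite extension $E$ of $\Q_p$, with residue field $k$.

Frobenius elements are geometric, and the Artin map takes uniformizers to them. We write $\varepsilon$ for the cyclotomic character, of Hodge--Tate weight $-1$, and $\omega$ for the Teichm\"uller character. Fix $\chi\colon\Delta\to\cO^\times$, and put $\theta=\chi^{-1}\omega$. Let $\La=\cO[[\Gamma]]$, and let $\boldsymbol\chi\colon\Gal(K/F)\to\La^\times$ be the tautological extension of $\chi$.

On the arithmetic side, with $G_{F,p}$ the Galois group unramified outside $p$, we have
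$$Y=H^2(G_{F,p},\La(\boldsymbol\chi^{-1})(2)),\qquad Y'=H^2(G_{F,p},\La(\boldsymbol\chi)(-1)).$$
On the topological side, let $X_r$ be the adelic Bianchi space for $\GL_2/F$ whose level consists of the integral matrices with bottom row $(0,1)$ modulo $p^r$. The centre makes $H=\varprojlim H_1(X_r,\cO)$ a $\Gal(K/F)$-module. Let $I$ be the closed ideal of Hecke operators generated by $U_\p-1$, $U_\pb-1$, and $T_\fl-1-N\fl\,S_\fl$ for $\fl\nmid p$. Let $P$ be the $\chi$-part of $H/IH$. Section \ref{symbols} constructs a $\La$-linear map $\varpi\colon P\to Y$ from Steinberg symbols of elliptic units, smoothed at an auxiliary prime.

Call a prime $\fl\nmid p$ \emph{harmless} if $\omega(\fl)\ne1$ and $\theta(\fl)\ne\omega(\fl)^{\pm1}$. We assume throughout that
\begin{enumerate}
\item[(a)] $\chi$ differs from $1$, $\omega$ and $\omega^2$ on the inertia group at $\p$, and on that at $\pb$;
\item[(b)] the Galois group of the maximal abelian pro-$p$ extension of $F_1$ unramified outside $\p$ has trivial $\theta$-part;
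\item[(c)] the primes of $F$ that ramify over $\Q$ are harmless.
\end{enumerate}
Under (a), $Y$ is the $\chi$-part of $Y_K(1)$, where $Y_K$ is the unramified, $p$-split Iwasawa module of \cite{Sh2}. If $A=\mathrm{Cl}(F_1)\otimes\cO$, then $Y=0$ if and only if $A^{(\chi\omega^{-1})}=0$, and $Y'=0$ if and only if $A^{(\chi^{-1}\omega^2)}=0$.

\begin{thm}
The map $\varpi\colon P\to Y$ is an isomorphism at every prime of $\La$ outside the support of $Y'$. In particular, if $A^{(\chi^{-1}\omega^2)}=0$, then $\varpi$ is an isomorphism. In that case the Eisenstein component of $H$ for $\chi$ is cyclic over the Hecke algebra, and it is nonzero if and only if $A^{(\chi\omega^{-1})}\neq0$.
\end{thm}

The two eigenspaces of $A$ here are reflections of each other, so the hypothesis on $A$ plays the role of Vandiver's conjecture. Without it, the theorem still shows that $P$ is pseudo-null whenever $Y$ and $Y'$ are, as Greenberg's conjecture predicts. We do not settle the question of \cite{FKS} on the support of $Y'$, at nonsplit $p$, or when (a)--(c) fail.

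Over $\Q$, the upper bound for $P$ comes from the Galois action on the cohomology of modular curves; see \cite{FK}, \cite{Oh} and the survey \cite{Sh3}. Bianchi homology has no such action, and its Hida families are torsion over weight space. Goncharov related it to elliptic units \cite{Go}. Lecouturier, Sharifi, Shih and Wang \cite{LSSW}, following Sharifi and Venkatesh \cite{SV}, constructed Eisenstein maps from it to second Galois cohomology. Our $\varpi$ is a variant of their construction, and we have not compared normalizations. The main new assertion is injectivity. We know of no earlier upper bound for $P$ in terms of $Y$.

The idea is to consider all four ordinary refinements of the residual representation, two at each prime over $p$. The module $P$ belongs to one of them. A neighbouring one can be computed from the Borel--Serre boundary. Homology that is ordinary at $\p$ and completed at $\pb$ contains both, and Pa\v{s}k\=unas' theory \cite{Pa} supplies maps between the two. Their composite generates a local reducibility ideal, and this forces cyclicity. The required local-global compatibility is proved in Section \ref{lg}, at an Eisenstein ideal and with no nilpotent error. It uses the degree shifting method of \cite{ACC}, \cite{CN} and \cite{He}, together with ideas from \cite{Pan} and \cite{EP}. For other recent work that allows Eisenstein ideals, see \cite{AHTW}.

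\section{Cohomology}

Fix a prime $\q$ of $F$, split over $\Q$ and of norm $q$, whose Frobenius in $\Delta$ generates the inertia group at $\p$. By (a), both $\q$ and $\bar\q$ are harmless, and $\theta(\q)\ne1$. Let $S$ consist of the primes dividing $pq$ or the discriminant. We enlarge $\cO$ when convenient, and $(\ )^\vee$ denotes the Pontryagin dual.

\subsection{Galois cohomology}\label{gal}

Put $\chi_1=1$ and $\chi_2=\theta^{-1}$, viewed as $k$-valued characters. Let $R$ be the universal deformation ring of the pseudo-character $\chi_1+\chi_2$ of $G_{F,S}$. Its universal Cayley--Hamilton algebra $D$ has idempotents $e_1,e_2$ attached to $\chi_1,\chi_2$, unique up to conjugation. Put
$$B=e_2De_1,\qquad C=e_1De_2,\qquad J=BC\subset R.$$
We use the standard properties of these from \cite[\S\S1.4--1.5]{BC} and \cite{WWE}. Harmless primes do not affect the cohomology of modules with constituents $1$ and $\theta^{\pm1}$. Hence $\wt\La=R/J\cong\cO[[\Gamma\times\Gamma]]$ is the deformation ring of the pair $(\chi_1,\chi_2)$. If $\Theta$ is the universal ratio deforming $\theta$, then for finite $\wt\La$-modules $M$ we have
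\begin{equation}\label{ext}
\Hom_R(B,M)=H^1(G_{F,p},M(\Theta^{-1})),\qquad \Hom_R(C,M)=H^1(G_{F,p},M(\Theta)).
\end{equation}

For $v\mid p$, fix a Frobenius lift $g_v\in G_{F_v}$ with $\theta(g_v)\ne1$. After conjugation, the $e_i$ are polynomials in $g_v$. The corners of the elements of $G_{F_v}$ then span submodules $B_v\subset B$ and $C_v\subset C$. These are cyclic, since $H^1(F_v,k(\theta^{\pm1}))$ is one-dimensional by (a). A map in \eqref{ext} kills $B_v$ or $C_v$ exactly when its class is trivial at $v$. The reducibility ideal of the restriction to $G_{F_v}$ is $B_vC_v$.

Put $\wt Y=H^2(G_{F,p},\wt\La(\Theta)(1))$ and $\wt Y'=H^2(G_{F,p},\wt\La(\Theta^{-1}))$. The pseudo-character $1+\boldsymbol\chi\varepsilon^{-1}$ defines a surjection $\wt\La\to\La$, under which these specialize to $Y$ and $Y'$.

\begin{lemma}\label{galois}
We have $C=C_\pb$ and $H^2(G_{F,p},k(\theta))=0$. Let $\fP\supset J$ be a prime of $R$ with $\wt Y'_\fP=0$. After localization at $\fP$, there are $t,s_\p,s_\pb\in R$ such that
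$$J=(t),\qquad B_v=s_vB,\qquad R/(t,s_\p,s_\pb)\cong\wt Y.$$
\end{lemma}

\begin{proof}
By (a), condition (b) says that $H^1(G_{F,p},k(\theta))$ injects into $H^1(F_\pb,k(\theta))$. This gives $C=C_\pb$ by \eqref{ext}, and the vanishing of $H^2$ by the Euler characteristic formula.

The local $H^2$ of $k(\theta)(1)$ vanishes at $\p$ and $\pb$. So \eqref{ext} and Poitou--Tate duality give $B/(JB+B_\p+B_\pb)\cong\wt Y$. The cohomology of $\wt\La(\Theta^{-1})$ is computed by a complex $\wt\La^n\to\wt\La^{n-1}$ in degrees $1,2$, and $B/JB$ is the cokernel of its transpose. At $\fP$ the differential is onto, so $B/JB$ is free of rank one. Thus $B$ is cyclic there, and the rest follows.
\end{proof}

\subsection{Ordinary parts}

For a parabolic subgroup $\mathsf Q=\mathsf L\mathsf N$ of $\GL_n(\Q_p)$ and a locally admissible $\cO$-torsion representation $V$, let $H^a\Ord_{\mathsf Q}V$ be the ordinary part of $H^a(\mathsf N(\Z_p),V)$ \cite{Em}. Induction is unnormalized. We call an admissible representation \emph{cotorsion} if its dual is torsion over the Iwasawa algebra of a uniform open subgroup.

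Let $w\mid p$. Let $\mathsf T$ and $\bar{\mathsf B}$ be the diagonal and lower triangular subgroups of $\GL_2(F_w)$, and take ordinary parts for the upper triangular one. For $\{i,j\}=\{1,2\}$, put
$$\eta^{(i)}=\chi_i\otimes\chi_j\omega,\qquad \pi_i=\Ind_{\bar{\mathsf B}}^{\GL_2}\eta^{(i)}.$$
Then $H^0\Ord\pi_i=\eta^{(i)}$ and $H^1\Ord\pi_i=\eta^{(j)}$. A subscript $(i)$ denotes localization at $\eta^{(i)}$. By (a), the locally admissible representations with irreducible subquotients among $\pi_1,\pi_2$ form a block $\mathcal B_w$. Let $Z$ be the deformation ring of the pseudo-character $\chi_1+\chi_2$ of $G_{F_w}$.

\begin{proposition}[Pa\v{s}k\=unas]\label{pask}
The ring $Z$ acts naturally on the objects of $\mathcal B_w$, compatibly with twists by characters. There are exact contravariant functors $N_1,N_2$ from $\mathcal B_w$ to compact $Z$-modules, and natural maps $N_1\rightleftarrows N_2$, with the following properties.
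\begin{enumerate}
\item[a.] Both composites are multiplication by a generator $z$ of the reducibility ideal of $Z$.
\item[b.] There are natural exact sequences
$$0\to(H^1\Ord V)_{(i)}^\vee\to N_j(V)\to N_i(V)\to(H^0\Ord V)_{(i)}^\vee\to0.$$
On the outer terms, and on representations induced from $\mathsf T$, the ring $Z$ acts through $\eta_1+\eta_2\varepsilon^{-1}$, where $\eta_1\otimes\eta_2$ is the action of $\mathsf T$.
\item[c.] Let $\pi$ be a smooth principal series over $E$, induced from characters with ramified ratio. On the image of $\pi$ in an admissible unitary Banach representation in this block, $Z$ acts through the trace of a potentially crystalline representation with weights $0,1$ and Weil--Deligne representation $\mathrm{rec}(\pi\otimes|\det|^{-1/2})$. This trace depends only on $\pi$.
\end{enumerate}
\end{proposition}

For the action and parts a and b, see \cite[Theorem 1.5, \S7.1, \S8]{Pa}, whose Galois normalization differs from ours by $\varepsilon$. Here $N_i(V)=\Hom(V,\mathcal J_i)$ for an injective envelope $\mathcal J_i$ of $\pi_i$. Part c follows from the description of the universal unitary completion of $\pi$ in \cite{BB} and \cite{BE}. The central character is fixed in \cite{Pa}; as $p$ is odd, one reduces to that case by twisting by a square root of the pro-$p$ part of the central action. The action is also compatible with $g\mapsto{}^tg^{-1}$, which up to conjugation is the twist by the inverse central character. This operation takes a pseudo-character $\tau$ to $\tau^*\varepsilon^{-1}$, where $\tau^*(g)=\tau(g^{-1})$.

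\subsection{Bianchi spaces}\label{bianchi}

Let $X$ be the tower of Bianchi spaces of a fixed tame level, and $\partial X$ its Borel--Serre boundary. Isotropy groups have order prime to $p$. Cohomology has coefficients $E/\cO$ unless others are shown. We use three direct limits. The first, $\wt H^n$, is over all levels at $p$. For $\{v,w\}=\{\p,\pb\}$, the second, $H^n_v$, is the ordinary part at $v$ of the limit over levels containing the integral upper unipotent matrices at $v$. It is a representation of $\mathsf T(F_v)\times\GL_2(F_w)$. The third, $H^n_{\rm ord}$, is ordinary at both primes.

We use Hida theory in its usual form (see \cite{Hi}, \cite[\S5.2]{ACC}, \cite[\S2.2]{CN}, \cite{He}). Each limit is dual to the homology of a perfect complex over the relevant Iwasawa algebra. Its specializations compute the ordinary cohomology at finite level and in algebraic weights. For $X$, which has homotopy dimension $2$, these complexes lie in degrees $0,1,2$. Their second homology is thus a kernel of a map of projective modules, and so is reflexive.

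Let $\m$ be the maximal ideal of Hecke operators away from $S$ attached to $\chi_1+\chi_2$. We need two tame levels. One is level one. The other, called \emph{level $\q$}, is the direct summand of level $K_0(\q)$ on which $U'_\q-qS_\q$ is topologically nilpotent. Here $U'_\q$ is the double coset of $\mathrm{diag}(1,q)$ at $\q$. Since $\theta(\q)\ne1$, this selects one of the two refinements at $\q$.

\begin{lemma}\label{torsion}
At any tame level, $\wt H^n_c(X)$ and $\wt H^n(X)_\m$ vanish for $n\ne1$. The groups $H^n_v(X)$ and $H^n_{c,v}(X)$ are cotorsion, and $H^2_v(X)=0$.
\end{lemma}

\begin{proof}
The completed homology of a hyperbolic $3$-manifold is torsion \cite{CE}. In degree $2$ it is also torsion-free, hence zero. The boundary has completed cohomology only in degree $0$, and $\wt H^0(X)_\m=0$ because $\theta\ne\omega^{\pm1}$. This gives the first claim.

For the second, specialize at $v$ to a weight $\mathrm{Sym}^a$ with $a>0$. This can only increase ranks. The weight is not parallel, so the interior cohomology vanishes in characteristic zero \cite{Ha}. At principal level $w^n$ the boundary cohomology has dimension $O(p^{3n})$, whereas the index grows like $p^{4n}$. So the ranks are zero, by Harris' growth formula \cite{CE}. The last claim follows by torsion-freeness.
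\end{proof}

From now on we localize at $\m$ and take level one or level $\q$. Let $H_n^{ij}$ be the dual of $H^n_{\rm ord}(X)$, localized at $\eta^{(i)}$ at $\p$ and at $\eta^{(j)}$ at $\pb$. It is finite over the weight algebra $\Omega$, the Iwasawa algebra of the pro-$p$ part of $\mathsf T(O\otimes\Z_p)$. Define $\partial_n^{ij}$ in the same way from $\partial X$.

The representation $\wt H^0(\partial X)$ is a sum $\Pi_1\oplus\Pi_2$, according to the order of the two global characters on the torus. Here $\Pi_i$ is induced from a cofree $\Omega$-module of corank one, and its irreducible subquotients are $\pi_i\otimes\pi_i$. On its ordinary parts the Hecke operators act through an isomorphism $\wt\La\cong\Omega$. It contributes a free module of rank one to each of $\partial_0^{ii}$, $\partial_1^{12}$, $\partial_1^{21}$ and $\partial_2^{jj}$, where $j\neq i$, and nothing else.

\begin{lemma}\label{harder}
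Let $i\ne j$. Then $H_2^{ii}$ is free of rank one over $\Omega$, with Hecke action through $\wt\La\cong\Omega$. The module $H_1^{ii}$ is torsion, and $H_2^{ij}=0$. Each of the two summands of $\partial_1^{ij}$ maps to $H_1^{ij}$ with torsion cokernel.
\end{lemma}

\begin{proof}
The determinant twists of weights $\mathrm{Sym}^a\otimes\overline{\mathrm{Sym}}{}^b$ with $|a-b|$ large are Zariski dense in $\Omega$. For these, \cite[Theorem 2]{Ha} says the following. Restriction to the boundary is injective, and it is bijective in degree $2$. In degree $1$ its image is the graph of a map between the summands attached to a torus character and to its Weyl conjugate. This map is an intertwining isomorphism times a ratio of two Hecke $L$-values. For one ordering of the summands both are absolutely convergent Euler products, so the ratio is finite and nonzero.

This gives the claims over the fraction field of $\Omega$. The modules $H_2^{ii}$ and $H_2^{ij}$ are reflexive over a regular local ring, which gives the rest.
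\end{proof}

Given $v$ and $i$, let $V=V(v,i)$ be the component of $H^1_v(X)_{(i)}$ in $\mathcal B_w$. Let $V_!\subset V$ be the image of compactly supported cohomology. Put $N=N_i(V)$ and $N'=N_j(V)$, where $j\ne i$. Let $H_1^{\rm mix}$ be the one of $H_1^{12},H_1^{21}$ with index $i$ at $v$. By Lemma \ref{torsion}, the ordinary parts of $V$ at $w$ in degrees $0,1$ compute $H^1_{\rm ord}$ and $H^2_{\rm ord}$. Proposition \ref{pask} and Lemma \ref{harder} therefore give exact sequences
\begin{equation}\label{two}
\begin{gathered}
0\to H_2^{ii}\to N'\xrightarrow{\alpha}N\to H_1^{ii}\to0,\\
0\to N\xrightarrow{\beta}N'\to H_1^{\rm mix}\to0,
\end{gathered}
\end{equation}
in which $\alpha\beta$ and $\beta\alpha$ are multiplication by $z$. Lift the weight variables at $w$ from $Z/z$ to $Z$. Then $N$ and $N'$ are finite over $\Omega[[z]]$, by Nakayama's lemma.

\begin{lemma}\label{regular}
We have $N=N_i(V_!)$, and $z$ is injective on $N$.
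\end{lemma}

\begin{proof}
The quotient $V/V_!$ embeds in $V_\partial=H^1_v(\partial X)_{(i)}$. This comes from $\Pi_j$, so at $w$ it is induced, with subquotients $\pi_j$. Hence $N_i(V_\partial)=0$, which is the first claim, and $z$ kills $N_j(V_\partial)$.

Localize at the prime $(z)$ of $\Omega[[z]]$. As $H_1^{ii}$ is torsion, $\alpha$ becomes surjective, so $N'/zN'=H_1^{\rm mix}$. By Lemma \ref{harder}, $N_j(V_\partial)$ maps onto this quotient, hence onto $N'$. Thus $zN'=0$ and $N=0$ after localization.

Before localization, $\beta$ embeds $N[z]$ in $\ker\alpha=H_2^{ii}$. The former is $\Omega$-torsion by what we just showed, and the latter is torsion-free. So $N[z]=0$.
\end{proof}

\section{Local-global compatibility}\label{lg}

\subsection{The statement}

\begin{proposition}\label{compat}
There is a set $\Sigma$ of primes, with Frobenius elements dense in $G_{F,S}$, such that the following holds for both tame levels and all $(v,i)$. The ring $R$ acts continuously on $V_!$, and the trace of $\Fr_\fl$ acts as $T_\fl$ for $\fl\in\Sigma$. The action of $Z$ is through the restriction map $Z\to R$, and $\mathsf T(F_v)$ acts through the image of $R$. Finally, $B_vC$ acts as zero if $i=1$, and $C_vB$ acts as zero if $i=2$.
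\end{proposition}

Let $\wt X$ be the tower of locally symmetric spaces of the quasi-split group $U(2,2)$ for $F/\Q$. It has complex dimension $4$. We follow the conventions of \cite[\S2.2]{ACC}, using $v$ to identify the group at $p$ with $\GL_4(\Q_p)$. The Siegel Levi subgroup is $\GL_2/F$. Its lower right block is $\GL_2(F_v)$, and its upper left block is $\GL_2(F_w)$ composed with inverse transpose about the antidiagonal. Let $\mathsf Q=\mathsf L\mathsf N$ be the standard parabolic of type $(1,2,1)$. Let $H^n_{\mathsf Q}$ denote the ordinary part of the limit of cohomology over levels containing $\mathsf N(\Z_p)$.

Choose a prime $m>9$ not dividing $p\,|\Delta|\,|k^\times|$. Let $\psi$ be a character of $G_F$ of order $m$, ramified at a single split prime $\lambda\notin S$. Put $\nu=\psi\psi^c$, with $c$ complex conjugation, and require that $\nu(\p)\ne1$. The Chebotarev theorem gives infinitely many possible $\lambda$. We assume that $k$ was first made large enough to contain the finitely many eigenvalues in the proof of Lemma \ref{shift}, and only then adjoin $\mu_{pm}$ to $\cO$.

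Twist the Bianchi cohomology by $\psi\circ\det$. Choose a tame level for $\wt X$ that is hyperspecial outside $S\cup\{\lambda,\bar\lambda\}$ and decomposed with respect to the Siegel parabolic. We take its Levi part to be our tame level, cut down by $\psi\circ\det$ at $\lambda$. At a split prime $\fl$, the Satake map takes the Hecke polynomial of $U(2,2)$ to the polynomial with roots
\begin{equation}\label{satake}
\psi(\fl)\gamma_{\fl,1},\quad\psi(\fl)\gamma_{\fl,2},\quad
N\fl^3/\psi(\bar\fl)\gamma_{\bar\fl,1},\quad N\fl^3/\psi(\bar\fl)\gamma_{\bar\fl,2},
\end{equation}
where the $\gamma_{\fl,n}$ are the formal roots of $x^2-T_\fl x+N\fl\,S_\fl$. Let $\wt\m$ be the resulting pullback of $\m$.

Take $\fl$ whose Frobenius is the product of generators of tame inertia at $\p$ and at $\lambda$. By (a) and the choice of $m$, no ratio of two of the residual roots \eqref{satake} is $N\fl$. That is, $\wt\m$ is generic. The theorem of Caraiani and Scholze \cite{CS}, in the form proved by Koshikawa \cite[Theorem 1.3]{Ko}, needs no other hypothesis. It gives
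\begin{equation}\label{vanish}
H^n(\wt X,k)_{\wt\m}=0\ \ (n<4),\qquad H^n_c(\wt X,k)_{\wt\m}=0\ \ (n>4)
\end{equation}
at every level.

\subsection{The boundary}

We recall the ordinary parts of an induced representation (\cite[\S3]{Hx}, \cite{He}). Let $\mathsf P=\mathsf M\mathsf U$ be a parabolic of $\GL_4(\Q_p)$ and $\sigma$ an admissible representation of $\mathsf M$. Then $\Ind_{\mathsf P}^{\GL_4}\sigma$ is filtered by the double cosets $\mathsf Px\mathsf Q$. Let a subscript $x$ denote conjugation by $x^{-1}$. The group $H^n\Ord_{\mathsf Q}$ of the piece for $x$ is induced to $\mathsf L$ from a representation of $\mathsf L\cap\mathsf P_x$ whose restriction to $\mathsf L\cap\mathsf M_x$ is
\begin{equation}\label{bruhat}
H^{n-d_x}\Ord_{\mathsf Q\cap\mathsf M_x}(\sigma_x)\otimes\delta_x^{-1}.
\end{equation}
Here $d_x=\dim(\mathsf N\cap\mathsf U_x)$, and $\delta_x$ is $\varepsilon$ composed with the determinant on the Lie algebra of that group. If $\mathsf L\not\subset\mathsf P_x$, the induction is from a Borel subgroup of $\mathsf L$, and the result is cotorsion.

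The completed cohomology of a Borel--Serre stratum, with or without compact supports, is induced from that of its Levi subgroup (see \cite[\S5.4]{ACC}).

\begin{lemma}\label{small}
The representation $H^3_{\mathsf Q}(\partial\wt X)$ of $\mathsf L$ is cotorsion.
\end{lemma}

\begin{proof}
The Siegel stratum is open, and its complement is homotopy equivalent to the Klingen stratum. It suffices to treat the first with compact supports and the second without, and to consider only those $x$ with $\mathsf L\subset\mathsf P_x$. For the Siegel stratum, the groups \eqref{bruhat} are then twists of groups $H^*_{c,\p}(X)$ or $H^*_{c,\pb}(X)$, and Lemma \ref{torsion} applies. For the Klingen stratum we have $\mathsf M_x=\mathsf L$, so $d_x$ is $0$ or $5$. Its Levi subgroup gives open modular curves, with cohomology in degrees $0$ and $1$. These pieces do not reach degree $3$.
\end{proof}

\begin{lemma}\label{shift}
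A twist of $V_!$ is a Hecke-equivariant subquotient of $H^3_{\mathsf Q}(\partial\wt X)_{\wt\m}$. Let $\eta_1\otimes\eta_2$ be the action of $\mathsf T(F_v)$ on $V_!$, and $\tau$ the pseudo-character given by $Z$. Let $\wt\eta_1,\wt\tau,\wt\eta_4$ be the same data for the three factors of $\mathsf L$. On this subquotient,
\begin{equation}\label{dictionary}
\wt\eta_1=\psi\eta_1,\qquad
\wt\tau\varepsilon^{-1}=(\psi\tau)^{c*}\varepsilon^{-3},\qquad
\wt\eta_4\varepsilon^{-3}=\psi\eta_2\varepsilon^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The induction of $\sigma=\wt H^1(X)_\m\otimes\psi$, placed in degree $1$, is a direct summand of the completed cohomology of the Siegel stratum. The same holds with compact supports. Take the double coset that puts $\GL_2(F_v)$ in positions $1,4$. The roots of $\mathsf N\cap\mathsf U_x$ are then $(2,4)$ and $(3,4)$. So $d_x=2$, and $\delta_x^{-1}(a,g,d)=\varepsilon(\det g)^{-1}\varepsilon(d)^2$. In total degree $3$ this piece is $H^1_v(X)_\m$, twisted as in \eqref{dictionary}.

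There are three other double cosets. In each, position $1$ or position $4$ belongs to the block at $w$. The element $p$ in that position has finitely many residual eigenvalues before twisting, and twisting multiplies them by $\psi(w)^{-1}$ rather than $\psi(v)$. As $\nu(v)$ has order $m$, these pieces vanish on localizing at the residual characters $\wt\eta_1,\wt\eta_4$ of \eqref{dictionary}.

Finally, the map from the compactly supported cohomology of the open stratum to its usual cohomology factors through the cohomology of $\partial\wt X$. Its image is therefore a subquotient of the latter.
\end{proof}

\subsection{The middle degree}

Let $W$ be the direct summand of $H^4_{c,\mathsf Q}(\wt X)_{\wt\m}$ cut out by the residual characters and the block in \eqref{dictionary}. By \eqref{vanish}, the corresponding summand $W_0$ of $H^3_{\mathsf Q}(\partial\wt X)_{\wt\m}$ injects into $W$. Let $\mathbb T$ be the profinite algebra of endomorphisms of $W$ generated by the Hecke operators at good split primes and the values of $\wt\eta_1$, $\wt\tau$ and $\wt\eta_4$.

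\begin{lemma}\label{middle}
There is a continuous four-dimensional pseudo-character $T_\psi\colon G_F\to\mathbb T$, unramified outside $S\cup\{\lambda,\bar\lambda\}$, whose Frobenius polynomials at good split primes are the Hecke polynomials. On $G_{F_v}$ it equals $\wt\eta_1+\wt\tau\varepsilon^{-1}+\wt\eta_4\varepsilon^{-3}$. If $f$ is the characteristic polynomial of $g_v$ for the sum of the last two terms, then
\begin{equation}\label{flag}
T_\psi\big((g-\wt\eta_1(g))f(g_v)h\big)=0\qquad(g\in G_{F_v},\ h\in G_F).
\end{equation}
\end{lemma}

\begin{proof}
First, $\mathbb T$ acts faithfully on $W/W_0$. Indeed, by \eqref{vanish}, the minimal complex that computes $W^\vee$ over the Iwasawa algebra has no terms above degree $4$. So $W^\vee$ lies in a free module. Suppose that $\delta\in\mathbb T$ has image in $W_0$. Then $(\delta W)^\vee$ is a submodule of $W^\vee$, and it is torsion by Lemma \ref{small}. Hence $\delta=0$.

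Next, let $\mathsf L_n$ be the $n$th congruence subgroup of $\mathsf L$, for $n\geq1$. Let $\xi_n$ be its character $1+p^ny\mapsto\zeta_p^{y_{22}}$, which is trivial modulo the maximal ideal $\m_\cO$. Consider the level consisting of the matrices that lie in $\mathsf L_n\mathsf N$ modulo $p^{n+1}$. By \eqref{vanish}, at this level $H^4_c(E(\xi_n))_{\wt\m}$ maps onto $H^4_c((E/\cO)(\xi_n))_{\wt\m}$. So the image of its ordinary part in $W$ contains that of $H^4_c(k)_{\wt\m}$. As $n$ varies, the latter images exhaust $W[\m_\cO]$.

Let $\Pi$ be the smooth $E[\mathsf L]$-module generated by the $\xi_n$-eigenvectors, for all $n$, in $H^4_{c,\mathsf Q}(\wt X,E)_{\wt\m}$. Its image in $W$ is $p$-divisible and contains $W[\m_\cO]$, so it is all of $W$. The surjection $\Pi\to W/W_0$ factors through interior cohomology. Interior cohomology is semisimple, and its constituents are finite parts of discrete automorphic representations $\pi$.

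Each such $\pi$ has a four-dimensional Galois representation $\rho_\pi$, by Shin's base change theorem \cite{Shin} and the results recalled in \cite[\S2.3]{ACC}. It is unramified outside $S\cup\{\lambda,\bar\lambda\}$ and matches the Hecke polynomials. At $v$ it is de Rham with weights $0,1,2,3$, and its semisimplified Weil--Deligne representation is given by the cuspidal support of $\pi_p$.

Suppose that $\pi$ contributes to the image of $\Pi$. On the middle factor, $\xi_n$ is a split fundamental stratum. An irreducible representation containing it is a principal series induced from characters with ramified ratio \cite[\S14]{BH}. So the cuspidal support of $\pi_p$ consists of four characters. By ordinarity, the first and last have slopes $0$ and $3$. Weak admissibility forces the other two slopes into $[1,2]$.

It follows that the ordinary part of the Jacquet module of $\pi_p$ is irreducible. It also follows that the parts of slope $0$ and of slope at most $2$ are weakly admissible. Hence $\rho_\pi|_{G_{F_v}}$ has a stable line with character $\wt\eta_1$, a quotient $\wt\eta_4\varepsilon^{-3}$, and a potentially crystalline middle piece with weights $1,2$. The ordinary part of $\pi_p$ maps to the admissible unitary Banach representation $\Hom_\cO(E,W/W_0)$. By Proposition \ref{pask}c, $\wt\tau\varepsilon^{-1}$ acts on its image as the trace of that middle piece.

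Thus $\mathbb T$ embeds in a product of $p$-adic fields, in each of which the lemma holds. The product of the traces of the $\rho_\pi$ takes values in $\mathbb T$, by compactness and the Chebotarev theorem.
\end{proof}

\subsection{Removing the twist}

\begin{proof}[Proof of Proposition \ref{compat}]
We vary $\psi$, as Scholze does in \cite[\S5.3]{Sc}. By Lemmas \ref{shift} and \ref{middle}, each $T_\psi$ gives a pseudo-character valued in the commutative profinite algebra generated on $V_!$ by the Hecke operators, $Z$ and $\mathsf T(F_v)$. Take three characters $\psi_1,\psi_2,\psi_3$ of order $m$, ramified over different rational primes, and put $f_n=\psi_n^cT_{\psi_n}$. By \eqref{satake},
$$f_n(\Fr_\fl)=\nu_n(\fl)T_\fl+T'_\fl,$$
with $T'_\fl$ independent of $n$.

Let $\mathcal G$ be the Galois group unramified outside $S$ and the $\lambda_n,\bar\lambda_n$. Let $\mathcal I_n$ be the closed normal subgroup generated by inertia at $\lambda_n$ and $\bar\lambda_n$. Let $\mathcal U\subset\mathcal G$ be the open and closed set on which the $\nu_n$ are pairwise distinct. Let $\Sigma$ consist of the split primes with Frobenius in $\mathcal U$. By Chebotarev, there are unique continuous functions $a,a'$ on $\mathcal U$ with $f_n=\nu_na+a'$ for all $n$.

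Any two of these equations determine $a$ and $a'$. So they are unchanged when we move within $\mathcal U$ by an element of one $\mathcal I_n$. Such a move changes only $\nu_n$, and can give it any unused value in $\mu_m$. As $m>9$, these moves connect each fibre of the surjection $\mathcal U\to G_{F,S}$. Hence $a,a'$ descend to $G_{F,S}$. For $\psi=\psi_1$ we get
$$T_\psi=\psi a+(\psi^c)^{-1}a'$$
on all of $\mathcal G$, since both sides are invariant under $\mathcal I_2\mathcal I_3$.

Choose $g_0\in\mathcal I_1$ with $\psi(g_0)\ne1=\psi^c(g_0)$, and put $e=(g_0-1)/(\psi(g_0)-1)$. Then $T_\psi(geh)=(\psi a)(gh)$ for all $g,h$. So $e$ is a central idempotent modulo the kernel of $T_\psi$. It follows that $a$ and $a'$ are pseudo-characters. By density, $a$ lifts $\chi_1+\chi_2$, and it has dimension $2$ because $p>4$. This defines the action of $R$. For $\fl\in\Sigma$ the two quadratic factors in \eqref{satake} are residually coprime. Hensel's lemma then gives $\det a(\Fr_\fl)=N\fl\,S_\fl$ and $a'=a^{c*}\varepsilon^{-3}$.

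On $G_{F_v}$, the four residual characters of $T_\psi$ are distinct. A decomposition with given residual summands is therefore unique \cite[Proposition 1.5.1]{BC}. Comparing with Lemma \ref{middle} and \eqref{dictionary}, we find
$$a|_{G_{F_v}}=\eta_1+\eta_2\varepsilon^{-1},\qquad a|_{G_{F_w}}=\tau.$$
This proves the claims about $Z$ and $\mathsf T(F_v)$.

Finally, insert $e$ into \eqref{flag}. In the Cayley--Hamilton algebra of $a$, the element $f(\psi(g_v)g_v)$ is a unit multiple of $e_i$. So $a((g-\eta_1(g))e_ih)=0$ for $g\in G_{F_v}$ and $h\in D$. Taking $h\in e_iDe_j$ gives $(e_jge_i)h=0$, which is the last claim.
\end{proof}

\section{The Eisenstein quotient}

\subsection{The upper bound}

\begin{theorem}\label{upper}
Let $\fP\supset J$ be a prime of $R$ with $\wt Y'_\fP=0$. At level one and at level $\q$, the module $(H_1^{11})_\fP$ is cyclic over $R_\fP$ and is killed by $s_\p$ and $s_\pb$. In particular, $(H_1^{11}/J)_\fP$ is a quotient of $\wt Y_\fP$. Moreover, the transfer from level one to level $\q$ is surjective on $(H_1^{11})_\fP$.
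\end{theorem}

\begin{proof}
We use \eqref{two} for three choices of $(v,i)$. In each case Proposition \ref{compat} applies to $N$, by Lemma \ref{regular}. So $N$ is a finite $R$-module, and $z$ acts on it injectively, as a generator of $B_wC_w$. Actions of $R$ obtained in different ways agree, since the Frobenius traces at $\Sigma$ generate $R$.

First take $(v,i)=(\pb,2)$. Then $C_\pb B=J$ kills $N$. As $z$ acts through $J$ and is injective, $N=0$. Now \eqref{two} gives a natural isomorphism
\begin{equation}\label{mixed}
H_1^{12}\cong N'\cong H_2^{22}.
\end{equation}
By Lemma \ref{harder}, $H_1^{12}$ is thus free of rank one over $R/J$.

Next take $i=1$ and either $v$, and localize at $\fP$. The ideal $B_vC=(ts_v)$ kills $N$. Since $z$ acts as a multiple of $t$, the element $t$ is injective on $N$. So $s_v$ kills $N$ and its quotient $H_1^{11}$. This holds for both $v$.

Now take $(v,i)=(\p,1)$, so that $H_1^{\rm mix}=H_1^{12}$. The map $N'\to N\times H_1^{12}$ given by \eqref{two} has kernel $\beta(N[z])=0$. Hence $N'$ too is a finite $R$-module on which $z$ acts through its image in $R$. Localize at $\fP$, and write $s=s_\pb$. By Lemma \ref{galois}, that image is $uts$ for a unit $u$. In particular, $s$ is injective on $N$. We claim that
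\begin{equation}\label{key}
\beta N=tN'.
\end{equation}
The inclusion $tN'\subset\beta N$ holds because $t$ kills $H_1^{12}$. Conversely, let $y\in N$. Since $s$ kills $H_1^{11}$, we have $sy=\alpha x$ for some $x\in N'$. Write $utx=\beta y'$. Then
$$\beta(sy)=zx=\beta(sy').$$
Both $\beta$ and $s$ are injective on $N$, so $y=y'$ and $\beta y\in tN'$.

By \eqref{key}, $N'/tN'=H_1^{12}$ is cyclic. So $N'$ is cyclic, as are $N\cong tN'$ and its quotient $H_1^{11}$. Lemma \ref{galois} gives the assertion about $\wt Y$.

It remains to compare the levels. Consider the composite of the transfer, the projection to level $\q$, and the pushforward back to level one. It acts on $H_2^{22}\cong\Omega$ by a scalar, which can be computed on the boundary. Let $\gamma,\gamma'$ be the roots of the Hecke polynomial at $\q$, with $\gamma$ the chosen one. Macdonald's formula for the spherical function gives the scalar $(q\gamma-\gamma')/(\gamma-\gamma')$. This is a unit, by the choice of $\q$. So the transfer is an isomorphism on the free rank one modules $H_2^{22}$, and hence on $H_1^{12}$ by \eqref{mixed}. By \eqref{key} and Nakayama's lemma, it is onto on $N'_\fP$. It is then onto on $N_\fP$ and on $(H_1^{11})_\fP$.
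\end{proof}

\section{Reciprocity}\label{symbols}

\subsection{Symbols of elliptic units}

We combine the trace argument of \cite{SV} with the smoothing at one prime that is customary for Eisenstein cocycles. We refer to \cite[Chapter II]{dS} for complex multiplication.

Identify $\Gal(F^{\rm ab}/F_r)$ with the group $\mathcal U_r$ of $s\in\widehat O^\times$ congruent to $1$ modulo $p^r$. The curves $\mathcal E_\fa=\mathbb C/\fa$, for fractional ideals $\fa$, have models over $F_1$ that are compatible with the natural isogenies, and for which Galois acts on the torsion $F/\fa$ through multiplication by $\mathcal U_1$. Fix compatible invariant differentials over $F_1$.

Let $n\geq 0$, and let $a\equiv1\bmod q^n$ be a primitive root modulo $p$. Every degree zero $\Z_p$-divisor supported on $\mathcal E_\fa[\q^n]$ is the divisor of a unique element of $\bar F(\mathcal E_\fa)^\times\otimes\Z_p$ fixed by the norm along $[a]$. This holds because the norm acts on constants by $a^2$. The construction is independent of $a$, and commutes with norms along isogenies and with translations by $\q$-power torsion. Let $\vartheta=\vartheta_{\fa,n}$ be the element with divisor $(0)-q^{-n}\mathcal E_\fa[\q^n]$. It is even. At a zero or pole, its value will mean its leading coefficient with respect to the fixed differential.

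Let $\Phi=\Phi_\q\otimes\Phi^\q$ be a $\Z_p$-valued Schwartz function on $\A^2$, invariant under the scalars $\mathcal U_r$. Suppose that it vanishes at vectors whose $p$-component is zero. Call a nonzero linear form $l$ on $F^2$ \emph{admissible} if $\Phi_\q$ has integral zero on every line parallel to $\ker l$. Two independent admissible forms $l,l'$ give coordinates in which $\Phi$ is a finitely supported function on $(F/\fa)^2$, for small $\fa$. For large $n$, put
$$\langle l,l'\rangle(\Phi)=\sum_{x,y}\Phi(x,y)\{\vartheta(x),\vartheta(y)\}\in K_2(F_r)\otimes\Z_p.$$
Here the sum over a Galois orbit means the transfer from its field of definition.

By admissibility and the projection formula, a factor of $\vartheta$ that is invariant under enough $\q$-power torsion contributes nothing. So the symbol is independent of $n$ and, by the norm relation, of $\fa$. Rescaling $l$ by $b\in F^\times$ changes only the leading coefficients. This gives
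\begin{equation}\label{scale}
\langle bl,l'\rangle(\Phi)-\langle l,l'\rangle(\Phi)=\{b^{-1},u_l(\Phi)\},\qquad
u_l(\Phi)=\prod_y\vartheta(y)^{\Phi(0,y)}.
\end{equation}
The element $u_l(\Phi)$ involves no zeros or poles of $\vartheta$, so it does not depend on $l'$.

\begin{lemma}\label{cocycle}
For pairwise independent admissible forms $l_1,l_2,l_3$, we have
$$\big(\langle l_1,l_2\rangle+\langle l_2,l_3\rangle+\langle l_3,l_1\rangle\big)(\Phi)=0.$$
\end{lemma}

\begin{proof}
By \eqref{scale}, the sum is unchanged by rescaling, so suppose that $l_1+l_2+l_3=0$. Let $\mathcal A\subset\mathcal E_\fa^3$ be the surface $w_1+w_2+w_3=0$, and view $\Phi_\q$ as a function on $\mathcal A[\q^n]$. On the open set where no $w_i$ is $\q^n$-torsion, consider the class
$$\Xi=\sum_{x\in\mathcal A[\q^n]}\Phi_\q(x)\sum_{i\in\Z/3}\vartheta(w_i+x_i)\cup\vartheta(w_{i+1}+x_{i+1})$$
in continuous \'etale cohomology with coefficients $\Z_p(2)$. Its residue along $w_1=-\xi$ is, up to sign and written additively,
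$$\sum_x\Phi_\q(x)\big(1_{x_1=\xi}-q^{-n}\big)\big(\vartheta(w_2+x_2)-\vartheta(w_3+x_3)\big).$$
The terms with $q^{-n}$ vanish by admissibility. The others vanish because $w_3+x_3=-(w_2+x_2)$ when $x_1=\xi$. The remaining residues vanish by symmetry, so $\Xi$ extends to $\mathcal A$ by purity.

The trace $[a]_*$ acts on the geometric $H^j$ of $\mathcal A$ by $a^{4-j}$. By the Hochschild--Serre spectral sequence, $\prod_{j=2}^4([a]_*-a^j)$ kills $\Xi$. But $[a]_*\Xi=\Xi$, and the $1-a^j$ are units since $p\ge7$. So $\Xi=0$.

The support of $\Phi^\q$ consists of nonzero torsion points of order prime to $\q$. Each lies on at most one of the removed curves, namely one with equation $w_i=0$. Specialize $\Xi$ at these points, using the parameter on $\mathcal E_\fa$ in that case, and sum with weights $\Phi^\q$. We get the identity in $H^2(F_r,\Z_p(2))$, into which $K_2(F_r)\otimes\Z_p$ injects \cite{Ta}.
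\end{proof}

Let $\GL_2(\A)$ act on functions of column vectors $(x,y)$ by $(g\Phi)(\xi)=\Phi(g^{-1}\xi)$. Let $\Phi_r$ have components
$$1_{O_p\times(1+p^rO_p)}\ \text{ at }p,\qquad
q\,1_{O_\q\times\q O_\q}-1_{O_\q^2}\ \text{ at }\q,\qquad 1_{O_\fl^2}\ \text{ elsewhere}.$$
It is fixed by the intersection $\mathcal K_r$ of $K_0(\q)$ with the level of $X_r$. Let $X_{r,\q}$ be the corresponding Bianchi space.

For each coset $g\mathcal K_r$, take the complex of tuples of pairwise independent forms admissible for $g\Phi_r$. There are infinitely many admissible directions, so the sum of these complexes resolves $\Z[\GL_2(\A)/\mathcal K_r]$. By Lemma \ref{cocycle}, $\langle l,l'\rangle(g\Phi_r)$ is a $\GL_2(F)$-invariant $1$-cocycle on this resolution. It defines
$$\varpi_r\colon H_1(X_{r,\q},\Z_p)=H_1(\GL_2(F),\Z_p[\GL_2(\A)/\mathcal K_r])\to K_2(F_r)\otimes\Z_p.$$
The same map results if we impose further nonempty open local conditions on the forms, equivariantly in $g$.

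\begin{lemma}\label{eis}
The maps $\varpi_r$ take values in $K_2(O_{F_r}[1/p])\otimes\Z_p=H^2(G_{F_r,p},\Z_p(2))$, and they are compatible with corestriction. They take the central action to the Galois action. They kill $I$ and $U'_\q-qS_\q$, where $T_\q$ is omitted from $I$ at this level.
\end{lemma}

\begin{proof}
We may use only those $l$ for which $l\circ g$ is close to a multiple of $y$ at $\p$ and at $\pb$. Every point at which $\vartheta$ is evaluated then has order divisible by $\p\pb$. The values are units \cite[II.2.4]{dS}, and they satisfy the reciprocity law $\vartheta_{s\fa}(sx)=\mathrm{Art}(s)\vartheta_\fa(x)$. This gives the claims about the target and the centre. Compatibility in $r$ follows from $\Phi_r=\sum_{s\in\mathcal U_r/\mathcal U_{r+1}}s\Phi_{r+1}$.

Counting sublattices of prime index gives
$$T_\fl\Phi_r=(1+N\fl\,S_\fl)\Phi_r,\qquad U_v\Phi_r=\Phi_r,\qquad U'_\q\Phi_r=qS_\q\Phi_r.$$
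A form admissible for $\Phi_r$ is admissible for each translate that occurs in these sums. At $\q$, this is because the coset representatives $\left(\begin{smallmatrix}1&0\\bq&q\end{smallmatrix}\right)$ exclude only kernel directions with $y/x\in\q O_\q$, all of which are already excluded for $\Phi_r$. So the same identities hold for $\varpi_r$.
\end{proof}

Let $P_\q$ be the $\chi$-part of the quotient of $\varprojlim H_1(X_{r,\q},\cO)$ by the operators in Lemma \ref{eis}. We obtain a $\La$-linear map $\varpi_\q\colon P_\q\to Y$.

We define $\varpi$ to be its composite with the transfer from level one. This kills $T_\q-1-qS_\q$ as well. Indeed, on transferred classes $U'_\q$ satisfies the Hecke polynomial at $\q$, and under $\varpi_\q$ it becomes the unit $qS_\q$. So $\varpi$ is a map $P\to Y$.

\subsection{Surjectivity}

Let $u$ be the $\chi$-component of $u_x(\Phi_1)$, where $x$ is the first coordinate form. Up to the factor $q\chi(\q)-1$, which is a unit, this is the standard generator of the $\chi$-part of the elliptic units of $F_1$. By Rubin's theorem \cite[Theorem 3.3]{Ru}, its index in the $\chi$-part of the units is the order of $A^{(\chi)}$. That group is trivial, since $H^2(G_{F,p},k(\theta))=0$. So $u$ gives a nonzero class in $H^1(G_{F,p},k(\theta))$.

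\begin{lemma}\label{values}
Let $\fl=(\pi)$ be a principal prime outside $S$ with $\theta(\fl)\ne1$. Then $\{\pi,u\}$ lies in the image of $\varpi_1\otimes\cO$.
\end{lemma}

\begin{proof}
Let $\mathcal H=\GL_2(O[1/\pi])\cap K_0(p\q)$, and put $\Phi_\chi=\sum_{s\in(O/p)^\times}\chi(s)^{-1}s\Phi_1$. Let $M$ be the $\cO$-span of its $\GL_2(F_\fl)$-translates. Indicator functions of lattices span the $O_\fl^\times$-invariant Schwartz functions on $F_\fl^2$, so $M$ is that space with the $\mathcal H$-action twisted by $\chi$. It is the image of an $\mathcal H$-submodule $\wt M$ of $\cO[\GL_2(\A)/\mathcal K_1]$, which is the same twist of $\cO[\GL_2(F_\fl)/\GL_2(O_\fl)]$.

By strong approximation and (a), each vector of $\wt M$ is multiplied by a nontrivial value of $\chi$ under some element of $\mathcal H$. So the kernel of $\wt M\to M$ has no coinvariants, and $H_1(\mathcal H,\wt M)\to H_1(\mathcal H,M)$ is onto. It therefore suffices to evaluate our cocycle on a class in $H_1(\mathcal H,M)$.

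Let $\mathcal H^-$ be the lower triangular subgroup. Restriction to the line $x=0$ gives an exact sequence $0\to M_0\to M\to M_1\to0$ of $\mathcal H^-$-modules. Elements of $M_0$ are functions of $(\mathrm{ord}_\fl\,x,y/x)$. The unipotent elements translate $y/x$ by a dense subgroup of $F_\fl$, so their coinvariants are given by integration in $y/x$. On these coinvariants, $\mathrm{diag}(1,\pi)$ acts by $(N\fl\,\chi(\fl))^{-1}$, which reduces to $\theta(\fl)\ne1$. Hence $H_0(\mathcal H^-,M_0)=0$.

The matrix $\gamma=\mathrm{diag}(\pi,1)$ acts trivially on $M_1$. So $\gamma\otimes\Phi_\chi|_{x=0}$ is a $1$-cycle, and its class lifts to $H_1(\mathcal H^-,M)$. The form $x$ is admissible, and $\mathcal H^-$ rescales it. By \eqref{scale}, the cocycle based at $x$ takes an element with upper left entry $b$ to $\Phi\mapsto\pm\{b,u_x(\Phi)\}$. This factors through $M_1$. Its value on our class is $\pm\{\pi,u_x(\Phi_\chi)\}$, and we take the $\chi$-component.
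\end{proof}

\begin{proposition}\label{onto}
The map $\varpi_\q\colon P_\q\to Y$ is surjective.
\end{proposition}

\begin{proof}
The transition maps on ordinary $H_1$ are onto at $\m$, because $H_0$ vanishes there. By Nakayama's lemma, it is enough to show that the classes $\pi\cup u$ of Lemma \ref{values} span $H^2(G_{F,p},k(\theta)(1))$. If they do not, Poitou--Tate duality gives a nonzero $b\in H^1(G_{F,p},k(\theta^{-1}))$, trivial at $\p$ and $\pb$, that is orthogonal to all of them.

We have $H^2(G_{F,p},k)=0$, by the Euler characteristic formula. So on cocycles $b\cup u=da$ for a cochain $a$. By (b), the class $u$ is nontrivial at $\pb$. Hence $b$ and $u$ restrict to linearly independent homomorphisms on $G_{F_1}$. There is thus a commutator $\kappa=[g,h]$ in $G_{F_1}$ with
$$b(\kappa)=u(\kappa)=0,\qquad a(\kappa)=\pm\big(b(g)u(h)-b(h)u(g)\big)\ne0.$$
Choose $\sigma$ fixing the Hilbert class field, with $\theta(\sigma)\ne1$. In a large finite quotient of $G_{F,p}$, represent $\sigma$ and $\sigma\kappa$ as Frobenius elements of primes $(\pi)$ and $(\pi')$. These have the same ray class modulo $p^2$, so we may take $\pi/\pi'$ to be a $p$th power at $\p$ and $\pb$.

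At each place $w$ dividing $p\pi\pi'$, there is a unique $\beta_w$ with $b=d\beta_w$ on $G_{F_w}$. Then $a_w=a-\beta_w\cup u$ is a character of $G_{F_w}$. In compactly supported cohomology, $b\cup u$ is up to sign the boundary of $(a_w)_w$. So the pairing of $b$ with $(\pi/\pi')\cup u$ is
$$\pm\sum_wa_w(\mathrm{Art}_w(\pi/\pi'))=\pm\big(a_\pi(\sigma)-a_{\pi'}(\sigma\kappa)\big)=\mp a(\kappa).$$
For the last equality, note that $\theta$, $b$ and $u$ take the same values on $\sigma$ and $\sigma\kappa$, so that $\beta_\pi=\beta_{\pi'}$. As $a(\kappa)\ne0$, we have a contradiction.
\end{proof}

\subsection{Proof of the main theorem}

Let $\fP$ be a prime of $\La$ with $Y'_\fP=0$, and use the same letter for its preimage in $R$. Then $\wt Y'_\fP=0$. Since $H_0$ vanishes at $\m$, the modules $P$ and $P_\q$ are quotients of $H_1^{11}$ at level one and level $\q$. On both, $T_\fl$ acts as $1+N\fl\,S_\fl$, so $R$ acts through $\La$.

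By Theorem \ref{upper} and Proposition \ref{onto}, we have surjections
$$Y_\fP\twoheadrightarrow P_\fP\twoheadrightarrow(P_\q)_\fP\twoheadrightarrow Y_\fP.$$
A surjective endomorphism of a noetherian module is bijective. So all three maps are isomorphisms, and $\varpi_\fP$ is the composite of the last two.

If $A^{(\chi^{-1}\omega^2)}=0$, we may take $\fP$ to be maximal. The Eisenstein component of $H$ is a quotient of $H_1^{11}$, so it is cyclic by Theorem \ref{upper}. By Nakayama's lemma, it vanishes exactly when $P\cong Y$ does. \qed

\subsection{A special case}

Let $\chi=\omega^{2-n}$ with $n$ even and $2<n<p-1$, and let $\epsilon$ be the quadratic character of $F$. Then (a) holds. Decompose the cohomology of $\omega^{\pm(n-1)}$ over $\Q$ and apply Herbrand's theorem. One finds that (b) and the vanishing of $Y'$ hold if $p$ satisfies Vandiver's conjecture and
$$p\nmid B_{p+1-n}\,B_{n-1,\epsilon}\,B_{p-n,\epsilon}.$$
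These conditions allow $p$ to divide $B_n$, in which case $Y\ne0$. For example, they and (c) hold for $F=\Q(i)$, $p=37$ and $n=32$. There $\varpi$ is an isomorphism of nonzero modules.

\begin{thebibliography}{WWWW}
\bibitem[ACC]{ACC} P. Allen et al., Potential automorphy over CM fields, \textit{Ann. of Math.} \textbf{197} (2023).
\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne and D. Whitmore, Local-global compatibility of automorphic Galois representations over CM fields at $p$, arXiv:2607.11763.
\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, Families of Galois representations and Selmer groups, \textit{Ast\'erisque} \textbf{324} (2009).
\bibitem[BB]{BB} L. Berger and C. Breuil, Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Q_p)$, \textit{Ast\'erisque} \textbf{330} (2010).
\bibitem[BE]{BE} C. Breuil and M. Emerton, Repr\'esentations $p$-adiques ordinaires de $\GL_2(\Q_p)$ et compatibilit\'e local-global, \textit{Ast\'erisque} \textbf{331} (2010).
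\bibitem[BH]{BH} C. Bushnell and G. Henniart, \textit{The local Langlands conjecture for $\GL(2)$}, Springer, 2006.
\bibitem[CE]{CE} F. Calegari and M. Emerton, Completed cohomology: a survey, in \textit{Non-abelian fundamental groups and Iwasawa theory}, Cambridge, 2012.
\bibitem[CN]{CN} A. Caraiani and J. Newton, On the modularity of elliptic curves over imaginary quadratic fields, arXiv:2301.10509.
\bibitem[CS]{CS} A. Caraiani and P. Scholze, On the generic part of the cohomology of non-compact unitary Shimura varieties, \textit{Ann. of Math.} \textbf{199} (2024).
\bibitem[dS]{dS} E. de Shalit, \textit{Iwasawa theory of elliptic curves with complex multiplication}, Academic Press, 1987.
\bibitem[Em]{Em} M. Emerton, Ordinary parts of admissible representations of $p$-adic reductive groups I, II, \textit{Ast\'erisque} \textbf{331} (2010).
\bibitem[EP]{EP} M. Emerton and V. Pa\v{s}k\=unas, On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras, \textit{J. \'Ec. polytech. Math.} \textbf{7} (2020).
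\bibitem[FK]{FK} T. Fukaya and K. Kato, On conjectures of Sharifi, \textit{Kyoto J. Math.} \textbf{64} (2024).
\bibitem[FKS]{FKS} T. Fukaya, K. Kato and R. Sharifi, Modular symbols in Iwasawa theory, in \textit{Iwasawa Theory 2012}, Springer, 2014, 177--219.
\bibitem[Go]{Go} A. Goncharov, Euler complexes and geometry of modular varieties, \textit{Geom. Funct. Anal.} \textbf{17} (2008).
\bibitem[Ha]{Ha} G. Harder, Eisenstein cohomology of arithmetic groups. The case $\GL_2$, \textit{Invent. Math.} \textbf{89} (1987).
\bibitem[Hx]{Hx} J. Hauseux, Parabolic induction and extensions, \textit{Algebra Number Theory} \textbf{12} (2018).
\bibitem[He]{He} B. Hevesi, Ordinary parts and local-global compatibility at $\ell=p$, preprint, 2023.
\bibitem[Hi]{Hi} H. Hida, $p$-adic ordinary Hecke algebras for $\GL(2)$, \textit{Ann. Inst. Fourier} \textbf{44} (1994).
\bibitem[Ko]{Ko} T. Koshikawa, On the generic part of the cohomology of local and global Shimura varieties, arXiv:2106.10602.
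\bibitem[LSSW]{LSSW} E. Lecouturier, R. Sharifi, S.-C. Shih and J. Wang, Eisenstein cocycles for imaginary quadratic fields, preprint, 2025.
\bibitem[Oh]{Oh} M. Ohta, $\mu$-type subgroups of $J_1(N)$ and application to cyclotomic fields, \textit{J. Math. Soc. Japan} \textbf{72} (2020).
\bibitem[Pan]{Pan} L. Pan, The Fontaine--Mazur conjecture in the residually reducible case, \textit{J. Amer. Math. Soc.} \textbf{35} (2022).
\bibitem[Pa]{Pa} V. Pa\v{s}k\=unas, The image of Colmez's Montreal functor, \textit{Publ. Math. IH\'ES} \textbf{118} (2013).
\bibitem[Ru]{Ru} K. Rubin, The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields, \textit{Invent. Math.} \textbf{103} (1991).
\bibitem[Sc]{Sc} P. Scholze, On torsion in the cohomology of locally symmetric varieties, \textit{Ann. of Math.} \textbf{182} (2015).
\bibitem[Sh1]{Sh1} R. Sharifi, A reciprocity map and the two-variable $p$-adic $L$-function, \textit{Ann. of Math.} \textbf{173} (2011).
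\bibitem[Sh2]{Sh2} R. Sharifi, Reciprocity maps with restricted ramification, arXiv preprint, 2016.
\bibitem[Sh3]{Sh3} R. Sharifi, Through the lens of the Eisenstein ideal, arXiv:2610.04943.
\bibitem[SV]{SV} R. Sharifi and A. Venkatesh, Eisenstein cocycles in motivic cohomology, \textit{Compos. Math.} \textbf{160} (2024).
\bibitem[Shin]{Shin} S. W. Shin, On the cohomological base change for unitary similitude groups, appendix to a paper of W. Goldring, \textit{Compos. Math.} \textbf{150} (2014).
\bibitem[Ta]{Ta} J. Tate, Relations between $K_2$ and Galois cohomology, \textit{Invent. Math.} \textbf{36} (1976).
\bibitem[WWE]{WWE} P. Wake and C. Wang-Erickson, Pseudo-modularity and Iwasawa theory, \textit{Amer. J. Math.} \textbf{140} (2018).
\end{thebibliography}
\end{document}
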